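\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\TT{\mathcal{T}}
\def\Lam{\Lambda}
\def\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\hat{\widehat}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\mes{\operatorname{mes}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dv{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}

\begin{document}

\title{On disordered tilings by translates of a function}
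\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in dimensions two and higher, tiling by a function does not force long-range order: a positive Schwartz function can tile with an isotropic random set which is isomorphic to the Poisson process. In particular, mixing stealthy point processes exist. We also obtain tilings of positive entropy in the whole range predicted by counting degrees of freedom. On the line, we construct a positive function that tiles at level one, but not with any finite union of periodic sets at that level.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A function $f\in L^1(\R^d)$ and a discrete set $\Lam\subset\R^d$ form a \emph{tiling $f+\Lam$ at level $w$} if
\begin{equation}\label{1.1}
\sum_{\lambda\in\Lam}f(x-\lambda)=w\quad\text{a.e.}
\end{equation}
Our translation sets will have \emph{bounded density}, that is, a bounded number of points in each unit ball (for other sets see \cite{KL21,Tse26}). Most of them will be \emph{Delone sets}: uniformly discrete and relatively dense.

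On the line, a nonzero function of compact support tiles only with finite unions of periodic sets \cite{LM91,KL96}. Kolountzakis and Lev \cite{KL16} used a construction of Kargaev \cite{Kar82} to show that a Schwartz function can tile with other sets as well.

They also showed that if $\int f=1$, then \eqref{1.1} forces the Fourier transform of $\delta_\Lam=\sum_{\lambda\in\Lam}\delta_\lambda$ to equal $w\delta_0$ near the origin. After a dilation, this leads to the class $\TT_w$ of Delone sets $\Lam\subset\R^d$ such that
\begin{equation}\label{1.2}
\hat\delta_\Lam=w\,\delta_0\quad\text{in $B_1$,}
\end{equation}
where $B_r$ is the open ball of radius $r$ about the origin. If $\int f=1$ and $\supp\hat f\subset B_1$, then $f$ tiles at level $w$ with every set in $\TT_w$.

\subsection{}
How far from periodic can such a set be? The example in \cite{KL16} is asymptotic to $\Z$. The Fourier quasicrystals constructed in \cite{KS20,AKKV25}, and classified in \cite{OU20,Wei26,AK26}, are almost periodic. All these sets have Bragg peaks, i.e.\ their diffraction measures have atoms away from the origin.

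The same question arises in statistical physics, where sets satisfying \eqref{1.2} are called \emph{stealthy}. They are ground states of band-limited, positive-definite pair potentials, and simulations indicate that they can be amorphous \cite{TZS15}. On the other hand, Ghosh and Lebowitz \cite{GL18} proved that a stealthy point process is extremely rigid: its points in a bounded region are determined by those outside. See \cite{LR25} for a survey. As far as we know, the existence of a mixing stealthy point process has not been proved before.

\begin{theorem}\label{thmA}
Let $d\ge2$. There exist a positive, radial Schwartz function $f$ and a random Delone set $\Lam\subset\R^d$ such that:
\begin{enumerate}
\item almost surely, $f+\Lam$ is a tiling at level $1$;
\item the law of $\Lam$ is invariant under all isometries of $\R^d$;
\item $\Lam$ is isomorphic to the Poisson point process, by an isomorphism which commutes with isometries.
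\end{enumerate}
In particular $\Lam$ is mixing under translations, and its diffraction measure is absolutely continuous away from the origin.
\end{theorem}

The sets which we construct belong to $\TT_w$ for some $w$, so the process is stealthy.

\subsection{}
In fact the Poisson process can be replaced by any free system. Let $G$ be the group of translations, or the group of all isometries, of $\R^d$. By a \emph{free action} we mean a free, measure-preserving Borel action of $G$ on a standard probability space $(\Omega,\PP)$. Invariant null sets may always be discarded. We say that the action is \emph{realized in $\TT_w$} if there is an injective Borel map $\Omega\to\TT_w$ which commutes with $G$.

Let $w_d$ be the least covolume of a lattice packing of unit balls in $\R^d$. Thus $w_1=2$, $w_2=2\sqrt3$ and $w_3=4\sqrt2$.

\begin{theorem}\label{thmB}
\leavevmode
\begin{enumerate}
\item If $d\ge2$ and $w>w_d$, then every free action of $\R^d$ is realized in $\TT_w$.
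\item If $d\ge2$ and $w$ is large enough (depending only on $d$), then every free action of the isometry group is realized in $\TT_w$.
\item If $d=1$ and $w>2$, then a free action of $\R$ is realized in $\TT_w$ if and only if it has a unimodular eigenfunction of frequency $w$.
\end{enumerate}
\end{theorem}

So \thmref{thmA} has no analogue on the line, where a single eigenfunction survives in every stationary tiling. The constant $2$ in (iii) is sharp.

\subsection{}
A set in $\TT_w$ has $dw$ real coordinates per unit volume, while \eqref{1.2} imposes $\mes(B_1)$ real equations per unit volume. This count is behind the prediction that stealthy sets are massively degenerate whenever
\[
\chi:=\frac{\mes(B_1)}{2dw}<\frac12,
\]
see \cite{TZS15}. \thmref{thmB} covers only part of this range (in the plane, up to about $0.226$). The next result gives positive entropy in all of it, and allows spectral gaps of any shape. We denote by $L^*$ the dual of a lattice $L$.

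\begin{theorem}\label{thmC}
Let $L\subset\R^d$ be a lattice of density $w$. Let $U=-U$ be a bounded open set such that $U\cap L^*=\{0\}$ and $\mes(\overline U)<dw$. For a small $\eps>0$, let $Z$ be the compact space of all $u:L\to[-\eps,\eps]^d$ for which the set $\Lam=\{n+u(n):n\in L\}$ satisfies $\hat\delta_\Lam=w\delta_0$ in $U$. Then the shift action of $L$ on $Z$ has positive topological entropy.
\end{theorem}

For $U=B_1$ a suitable lattice exists whenever $\chi<1/2$, because $\R^d$ admits a lattice packing of balls with density at least $d\,2^{-d}$ \cite{Bal92}.

\subsection{}
In \cite[Section 6.1]{KL16} it was asked whether a function that tiles $\R$ must also tile with a finite union of periodic sets, either at the same level or at another one. This is the analogue for functions of the periodic tiling conjecture, which for sets was disproved in high dimensions by Greenfeld and Tao \cite{GT24}. At the same level the answer is negative.

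\begin{theorem}\label{thmD}
There is a positive, exponentially decaying Schwartz function $f$ on $\R$ which tiles at level $1$ with a Delone set, but does not tile at level $1$ with any finite union of periodic sets.
\end{theorem}

If the level may change, then for functions with this decay the answer is positive.

\begin{theorem}\label{thmE}
Let $f\in L^1(\R)$, and assume that the zeros of $\hat f$ have no finite accumulation point (as is the case if $f\ne0$ decays exponentially). If $f$ tiles with a nonempty set of bounded density, then it tiles at some level with a lattice.
\end{theorem}

We do not know whether the assumption on the zeros can be dropped.

\subsection{}
Section \ref{sec:corr} shows how to turn an approximate tiling into an exact one. Approximate tilings are built in Section \ref{sec:approx}, and Theorems \ref{thmA} and \ref{thmB} are deduced in Section \ref{sec:real}. Sections \ref{sec:ent}, \ref{sec:line} and \ref{sec:latt}, which can be read independently, contain the proofs of Theorems \ref{thmC}, \ref{thmD} and \ref{thmE}. Section \ref{sec:open} lists what remains open.

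\section{Correction of an approximate tiling}\label{sec:corr}

\subsection{}
We write $e(x)=e^{2\pi ix}$ and $\hat f(t)=\int f(x)e(-\langle t,x\rangle)\,dx$. A tempered distribution \emph{has the gap} $U$ if its Fourier transform vanishes in the open set $U$. Lebesgue measure is identified with the function $1$. For a scalar or vector-valued measure $\nu$ we put $\|\nu\|_*=\sup_x|\nu|(x+B_1)$.

For $x,x'\in\R^d$ let $[x,x']$ be the vector-valued measure defined by
\[
\int h\,d[x,x']=(x'-x)\int_0^1h\big(x+s(x'-x)\big)\,ds .
\]
Its distributional divergence is $\dv\,[x,x']=\delta_x-\delta_{x'}$.

\begin{theorem}\label{thm2}
Given $0<b<r$ and $A>0$, there is $\eta>0$ with the following property. Let $\mu$ be a positive measure with $\|\mu\|_*\le A$, and let $F,g$ be continuous real vector fields bounded by $\eta$. Assume that $\mu-1-\dv F$ has the gap $B_{2r}$. Then there is a vector field $u$, bounded by $1$ and with Lipschitz constant at most $1/2$, such that for the image $\mu'$ of $\mu$ under $x\mapsto x+u(x)$,
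\[
\mu'-1-\dv g\quad\text{has the gap $B_b$.}
\]
The field $u$ depends on $(\mu,F,g)$ in a Borel way which commutes with isometries.
\end{theorem}

We use the contraction principle, as in the version of Kargaev's argument given in \cite{KL16}, but without an underlying lattice. The idea of moving well-distributed points to get an exact quadrature also appears in the work of Bondarenko, Radchenko and Viazovska on spherical designs \cite{BRV13}.

\subsection{}
Fix a real, radial Schwartz function $\psi$ with $\hat\psi=1$ on $B_b$ and $\supp\hat\psi\subset B_r$. Let $X$ be the Banach space of bounded continuous real vector fields whose Fourier transform is supported by $\supp\hat\psi$, with the supremum norm. By Bernstein's inequality all derivatives of $u\in X$ are bounded, and $\|\nabla u\|\le C\|u\|$. Define two maps $X\to X$ by
\begin{align*}
H_1u(x)&=\int\psi(x-y)\,u(y)\,d(\mu-1)(y),\\
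H_2u(x)&=\int u(y)\int_0^1\big[\psi(x-y-su(y))-\psi(x-y)\big]\,ds\,d\mu(y).
\end{align*}
The values lie in $X$, being convolutions of $\psi$ with measures of finite $\|\cdot\|_*$ norm.

\begin{lemma}\label{lem2}
There is $C=C(\psi,A)$ such that, for $u,v$ in the unit ball of $X$,
\[
\|H_1u\|\le C\eta\|u\|,\qquad \|H_2u-H_2v\|\le C(\|u\|+\|v\|)\,\|u-v\|.
\]
\end{lemma}

\begin{proof}
The field $y\mapsto\psi(x-y)u(y)$ is in the Schwartz class, and its Fourier transform is supported in $B_{2r}$. So in the definition of $H_1$ we may replace $\mu-1$ by $\dv F$, which gives
\[
H_1u(x)=-\int\nabla_y\big[\psi(x-y)u(y)\big]\,F(y)\,dy .
\]
The first estimate follows. For the second, observe that for $|h|\le1$ the derivative in $h$ of $h\int_0^1[\psi(z-sh)-\psi(z)]\,ds$ is bounded by $C|h|(1+|z|)^{-d-1}$. It remains to put $z=x-y$ and integrate against $\mu$.
\end{proof}

\begin{proof}[Proof of \thmref{thm2}]
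Let $Hu=\psi*(F-g)-H_1u-H_2u$, and consider the closed ball of radius $4\eta\|\psi\|_{L^1}$ in $X$. The norm of $H(0)$ is at most half this radius. If $\eta$ is small, then by \lemref{lem2} the Lipschitz constant of $H$ on the ball is at most $1/2$. Hence the iterates of $0$ converge to a fixed point $u$. It has the required dependence on the data, and for small $\eta$ it obeys the required bounds.

Put $J=\int[y,y+u(y)]\,d\mu(y)$. Then $\dv J=\mu-\mu'$ and $\psi*(J-u)=H_1u+H_2u$. The equation $u=Hu$ therefore reads
\[
u=\psi*(F-g-J+u).
\]
As $\hat\psi=1$ on $B_b$, it follows that $F-g-J$ has the gap $B_b$. The same is then true of
\[
\mu'-1-\dv g=(\mu-1-\dv F)+\dv(F-g-J).\qedhere
\]
\end{proof}

\section{Construction of approximate tilings}\label{sec:approx}

\subsection{}
Fix a free action of $G$ on $(\Omega,\PP)$. An object in $\R^d$ which depends on $\omega\in\Omega$ is \emph{equivariant} if the dependence is Borel and commutes with $G$. For an equivariant set $E$ and every $T>0$, the probability that $0\in E$ equals the expected proportion of $B_T$ occupied by $E$. Thus uniform bounds on the density of $E$ are also bounds on this probability.

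An \emph{approximate tiling with parameters $(w,r,A,\eta)$} consists of an equivariant Delone set $\Lam_0$ and an equivariant continuous vector field $F$ such that, for $\mu=w^{-1}\delta_{\Lam_0}$,
\[
\|\mu\|_*\le A,\qquad |F|\le\eta,\qquad \mu-1-\dv F\ \text{has the gap }B_{2r}.
\]

We need the existence of maximal lacunary cross-sections (\cite{Kec92}, \cite[Section 2]{Slu17}). Let $R>0$ and $K=\{\gamma\in G:|\gamma(0)|\le R\}$. Then there is a Borel set $\mathcal C\subset\Omega$ such that $K\mathcal C=\Omega$, and no element of $K$ other than the identity maps a point of $\mathcal C$ into $\mathcal C$.

It follows that the equivariant set
\[
Y(\omega)=\{\gamma(0):\gamma\in G,\ \gamma^{-1}\omega\in\mathcal C\}
\]
is $R$-separated and meets every closed ball of radius $R$. We call it an \emph{$R$-net}. Each $y\in Y(\omega)$ comes from a unique $\gamma=\gamma_y$. Fix a Borel injection $\iota:\Omega\to[1,2]$, and give $y$ the \emph{label} $\iota(\gamma_y^{-1}\omega)$. Different points have different labels, since the action is free. Labels will be used to make all finite choices, such as that of a nearest point, equivariantly.

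\subsection{}
Our first construction works for both groups $G$. We place about $w\mes(V)$ points in each cell $V$ of a partition, and must round these numbers so that the errors do not accumulate. This is done by rounding a flow, a device used by Marks and Unger \cite{MU17}.

\begin{lemma}\label{lem31}
Let $d\ge2$. There is $C=C(d)$ such that for every $w\ge C$ there exists an approximate tiling with parameters $(w,2,C,Cw^{-1/d})$.
\end{lemma}

\begin{proof}
Define $\rho$ by $w\mes(B_{\rho/2})=5^d$. We may assume that $\rho\le1$. For $k\ge0$ let $Y_k$ be a $2^k\rho$-net. The Voronoi cells $V_y$ of $Y_0$ satisfy
\[
5^d\le m(y):=w\mes(V_y)\le10^d .
\]
Join two points of $Y_0$ by an edge if their distance is at most $2\rho$. The degrees in this graph are less than $5^d$. A \emph{flow} is an antisymmetric real function $\xi$ on the directed edges, and $\partial\xi(y)=\sum_{y'}\xi(y,y')$. We first construct an equivariant flow with $\partial\xi=m$.

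Let $p(x)$ be the point of $Y_0$ nearest to $x$. For $y\in Y_k$ let $\pi_k(y)$ be the nearest point of $Y_{k+1}$. Define $m_k$ on $Y_k$ by $m_0=m$ and $m_{k+1}(y')=\sum_{\pi_k(y)=y'}m_k(y)$. For each $y\in Y_k$, the closed Voronoi cells which meet the segment from $y$ to $\pi_k(y)$ provide a simple path in the graph from $p(y)$ to $p(\pi_k(y))$. Its vertices are within distance $\rho$ of the segment. Send the amount $m_k(y)$ along this path, and let $\xi_k$ be the sum of these flows over $y\in Y_k$. Then
\[
\partial\xi_k=M_k-M_{k+1},\qquad\text{where}\quad M_k(v)=\sum_{y\in Y_k,\ p(y)=v}m_k(y).
\]

The segments of level $k$ have length $O(2^k)$, and there are $O(2^{-kd})$ of them per unit volume. Hence a fixed ball meets one of them with probability $O(2^{k(1-d)})$. This is summable because $d\ge2$. By the Borel--Cantelli lemma, outside an invariant null set, every ball meets segments of only finitely many levels. So on any bounded set $\xi_k$ and $M_k$ vanish for large $k$, and $\xi=\sum\xi_k$ satisfies $\partial\xi=M_0=m$.

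Write $\xi=\xi'+\xi''$, where $\xi'$ is obtained by rounding $\xi$ towards zero. Both summands are flows, and $|\xi''|<1$. Therefore
\[
n(y):=\partial\xi'(y)=m(y)-\partial\xi''(y)
\]
is an integer between $1$ and $2\cdot10^d$. Let $\Lam_y$ be the image under $\gamma_y$ of $n(y)$ equally spaced points on the segment from $0$ to $(\rho/4,0,\dots,0)$. Then $\Lam_0=\bigcup_{y\in Y_0}\Lam_y$ is an equivariant Delone set, and $\mu=w^{-1}\delta_{\Lam_0}$ has $\|\mu\|_*\le C$. The measure
\[
\Phi=\sum_{y\in Y_0}\bigg(\frac1w\sum_{\lambda\in\Lam_y}[\lambda,y]+\int_{V_y}[y,x]\,dx-\frac1{2w}\sum_{y'}\xi''(y,y')\,[y,y']\bigg)
\]
satisfies
\[
\dv\Phi=\mu-1+\frac1w\sum_{y}\big(m(y)-n(y)-\partial\xi''(y)\big)\delta_y=\mu-1 .
\]
The term indexed by $y$ is supported within distance $2\rho$ of $y$ and has total variation at most $C\rho^{d+1}$. Hence $\|\Phi\|_*\le C\rho$. It remains to take $F=\varphi*\Phi$, where $\varphi$ is a real, radial Schwartz function with $\hat\varphi=1$ on $B_4$.
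\end{proof}

\subsection{}
For translations we can reach the constant $w_d$ by using slightly strained lattices. The next lemma is a volume-preserving variant of Katok's representation theorem \cite{Kat77}, and is also proved by means of nested regions.

\begin{lemma}\label{lem32}
Let $G=\R^d$, $d\ge2$. For every lattice $L$ and $\eps>0$ there is an equivariant smooth map $\Theta:\R^d\to\R^d/L$ with $\det\nabla\Theta=1$ and $|\nabla\Theta-I|\le\eps$.
\end{lemma}

Here $G$ acts on such maps by translating the argument.

\begin{proof}
Let $R_k=4^{k^2}R$ for $k\ge1$, where $R$ is large, and let $Y_k$ be a $3R_k$-net. The closed balls of radius $R_k$ centered at the points $y\in Y_k$ are the balls of level $k$. The \emph{shell} of such a ball is the part where $|x-y|\ge(1-2^{-k})R_k$, and the rest is its \emph{core}. Call a ball \emph{good} if it meets no shell of a higher level. Two good balls are either disjoint, or one lies in the core of the other.

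We claim that almost surely every bounded set lies in the core of a good ball. The origin is within $R_k/4$ of $Y_k$ with probability at least $c(d)>0$. It is within $2R_k$ of a shell of level greater than $k$ with probability at most $C\sum_{j>k}(2^{-j}+R_k/R_j)$, which tends to zero. Thus, with probability at least $c(d)$, for infinitely many $k$ the origin is within $R_k/4$ of the center of a good ball of level $k$. So the event in the claim has positive probability. This event is invariant, and the argument applies to $\PP$ conditioned on any invariant set of positive measure. Hence its probability is one.

In particular the shells of the good balls form a locally finite disjoint family, and each good ball has a \emph{parent}, the smallest good ball which strictly contains it. If $x$ is in none of these shells, put $\Theta(x)=x-y \bmod L$, where $y$ is the center of the smallest good ball containing $x$.

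Now take a good ball of level $k$. To simplify notation assume that its center is $0$, and let $y'$ be the center of its parent. Let $h$ be the representative of $y'\bmod L$ in a fixed bounded fundamental domain. Choose a smooth radial cutoff $\beta$, equal to $1$ on the core and the inner third of the shell, vanishing on the outer third and beyond, and with $|\nabla^j\beta|\le C(2^k/R_k)^j$ for $j=1,2$. The vector field
\[
v=\frac1{d-1}\Big(h\dv(\beta x)-\langle h,\nabla\rangle(\beta x)\Big)
\]
has zero divergence, equals $h$ where $\beta\equiv1$, and satisfies $|\nabla v|\le C4^k/R_k\le C/R$. Its time-one map $T$ preserves volume. If $R$ is large, then $|\nabla T-I|\le\eps$, $T(x)=x+h$ near the inner boundary of the shell, and $T(x)=x$ near the outer boundary. Hence $\Theta(x)=T(x)-y'\bmod L$ extends $\Theta$ smoothly across the shell.
\end{proof}

\begin{lemma}\label{lem33}
Let $G=\R^d$ and $w>w_d$. If $d=1$, assume that the action has a unimodular eigenfunction of frequency $w$. Then there are $r>1$ and $A$ such that approximate tilings with parameters $(w,r,A,\eta)$ exist for all $\eta>0$.
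\end{lemma}

\begin{proof}
Since $w>w_d$, there are a lattice $L$ of density $w$ and $r>1$ such that the nonzero vectors of $L^*$ are longer than $2r$. Choose a real Schwartz function $\varphi$ with $\hat\varphi=1$ on $B_{2r}$ and $\hat\varphi=0$ on $L^*\setminus\{0\}$. Let $V$ be the Voronoi cell of $L$ at the origin, and put
\[
\Phi_L=\sum_{n\in L}\int_V[n,n+x]\,dx .
\]
Then $\dv\Phi_L=w^{-1}\delta_L-1$. The measure $\Phi_L$ is $L$-periodic, and has mean zero because $V=-V$. Hence $\varphi*\Phi_L=0$.

Let $\eps\le1/4$ and take $\Theta$ from \lemref{lem32}. If $d=1$, take instead $\Theta(x)=x-x_0\bmod L$, where $e(wx_0)$ is the value of the eigenfunction. A lift of $\Theta$ is a volume-preserving diffeomorphism of $\R^d$, whose inverse $\Psi$ satisfies $|\nabla\Psi-I|\le2\eps$. Let $\Lam_0=\Psi(L)$, and let $\Phi$ be the image under $\Psi$ of the measure $\nabla\Psi\cdot\Phi_L$. Neither depends on the lift, so both are equivariant. The measure $\mu=w^{-1}\delta_{\Lam_0}$ has $\|\mu\|_*\le A(L)$, and the chain rule gives $\dv\Phi=\mu-1$.

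Put $F=\varphi*\Phi$. Then $\mu-1-\dv F$ has the gap $B_{2r}$, and
\[
F(\Psi(x))=\int\varphi\big(\Psi(x)-\Psi(z)\big)\,\nabla\Psi(z)\,d\Phi_L(z).
\]
The integrand differs from $\varphi(x-z)I$ by at most $C\eps(1+|x-z|)^{-d-1}$. As $\varphi*\Phi_L=0$, we get $|F|\le C\eps$, which is less than $\eta$ for small $\eps$.
\end{proof}

\section{Construction of disordered tilings}\label{sec:real}

\subsection{}
To make the tiling determine $\omega$, we store $\omega$ in the frequencies just outside the gap. (For the use of band-limited signals to embed dynamical systems, compare \cite{GuTs20}.) We need the following uniqueness statement.

\begin{lemma}\label{lem4}
There is $C=C(d)$ with the following property. If $\sigma$ is a measure with bounded masses on the union of two $R$-separated sets $Y,Y'$, and $\hat\sigma$ vanishes in a ball of radius $C/R$, then $\sigma=0$.
\end{lemma}

\begin{proof}
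We may assume that $R=1$ and that the ball is centered at the origin. By the Ingham--Kahane theorem (see \cite[Section 3]{LO17}), bounded data on a $\frac12$-separated set can be interpolated by a bounded function whose Fourier transform is supported in a ball $B_{C_1}$, with $C_1=C_1(d)$.

Fix $x_0\in Y\cup Y'$. At most one point $y_0\in Y$ has $|y_0-x_0|<1/2$. Interpolate the value $1$ at $x_0$ and the value $0$ at the points of $Y$ other than $y_0$. If $y_0$ exists and differs from $x_0$, multiply by $\sin\langle x-y_0,x_0-y_0\rangle$. The resulting function vanishes on $Y\setminus\{x_0\}$ but not at $x_0$. Do the same for $Y'$. Multiply the two functions together, and by a band-limited Schwartz function which is nonzero at $x_0$. If $C$ is large then $\sigma$ annihilates the product, so $\sigma(\{x_0\})=0$.
\end{proof}

\subsection{}
\begin{proof}[Proof of \thmref{thmB}]
We begin with the existence statements. In cases (i) and (iii) take $r,A$ from \lemref{lem33}, and in case (ii) take $r=2$ and $A=C(d)$ from \lemref{lem31}. Fix $1<b<r$ and let $\eta$ be given by \thmref{thm2}. These lemmas supply an approximate tiling $(\Lam_0,F)$ with parameters $(w,r,A,\eta)$, provided in case (ii) that $w$ is large.

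Choose a real, radial Schwartz function $k$ such that $\hat k$ is supported in $\{1<|t|<b\}$ and has no zeros in some open ball $B$. Let $Y$ be an $R$-net, with $R$ so large that \lemref{lem4} applies to $B$. Let $\nu$ be the measure on $Y$ whose mass at each point is the label of that point. Put $g=c\,(\nabla k)*\nu$, where the constant $c>0$ is small enough to ensure $|g|\le\eta$.

Apply \thmref{thm2} to $\mu=w^{-1}\delta_{\Lam_0}$, $F$ and $g$, and let
\[
\Lam(\omega)=\{\lambda+u(\lambda):\lambda\in\Lam_0\}.
\]
The map $x\mapsto x+u(x)$ is bi-Lipschitz, so $\Lam$ is an equivariant Delone set and $\mu'=w^{-1}\delta_\Lam$. Consequently
\[
w^{-1}\hat\delta_\Lam=\delta_0-4\pi^2c\,|t|^2\,\hat k\,\hat\nu\quad\text{in }B_b .
\]
This shows that $\Lam\in\TT_w$, and also that $\Lam$ determines $\hat\nu$ in $B$.

Suppose that $\Lam(\omega)=\Lam(\omega')$. By \lemref{lem4} the nets $Y(\omega)$ and $Y(\omega')$ coincide, together with their labels. So $\gamma_y^{-1}\omega=(\gamma'_y)^{-1}\omega'$ for every point $y$ of the net. By freeness, the element $\gamma=\gamma'_y\gamma_y^{-1}$ which takes $\omega$ to $\omega'$ does not depend on $y$. It fixes each $y$, so it is the identity, and $\omega=\omega'$.

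It remains to prove the necessity in (iii). Let $\varphi$ be a real Schwartz function on $\R$ with $\int\varphi=1$ and $\supp\hat\varphi\subset(-1,1)$. Let $\kappa$ be the rapidly decreasing primitive of $\delta_0-\varphi$. For $\Lam\in\TT_w$ we have $\varphi*\delta_\Lam=w$, so the function $wx+(\kappa*\delta_\Lam)(x)$ has derivative $\delta_\Lam$ and is constant modulo $1$. Hence
\[
\zeta(\Lam)=e\big(wx+(\kappa*\delta_\Lam)(x)\big)
\]
does not depend on $x$, and $\zeta(\Lam+h)=e(wh)\zeta(\Lam)$. This is the required eigenfunction.
\end{proof}

\begin{proof}[Proof of \thmref{thmA}]
Almost surely the distances between different pairs of Poisson points are different. So the isometry group acts freely, and \thmref{thmB}(ii) realizes the Poisson process in some $\TT_w$. Take a radial Schwartz function $\varphi\ne0$ with $\supp\hat\varphi\subset B_{1/2}$, and let $f$ be the multiple of $|\varphi|^2*|\varphi|^2$ whose integral is $1/w$. Then $f>0$, and $f$ tiles at level $1$ with every set in $\TT_w$. The last assertion holds because translations act on the Poisson process with Lebesgue spectrum in the orthogonal complement of the constants.
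\end{proof}

\section{Tilings of positive entropy}\label{sec:ent}

\subsection{}
In the setting of \thmref{thmC} the linearized equations need not be solvable, and we use symmetry in place of a contraction. Our tool is Dold's form of the Borsuk--Ulam theorem \cite[Theorem 6.2.6]{Mat03}.

\begin{theorem}[Dold]\label{dold}
Let a nontrivial finite group act on an $m$-connected space, and act freely on a finite simplicial complex of dimension at most $m$. Then there is no continuous equivariant map from the space to the complex.
\end{theorem}

Arguments of this kind were applied to periodic points of dynamical systems in \cite{TTY22}.

\subsection{}
For each large prime $p$ choose a sublattice $\Gamma\subset L$ of index $p$, so that the length of its shortest nonzero vector tends to infinity with $p$. In coordinates with respect to a basis of $L$, one may take the solutions of $\sum n_iq^{i-1}\equiv0\pmod p$, where $q=\lfloor (p-1)^{1/d}\rfloor$. By Poisson's formula, $(w/p)\,\delta_{\Gamma^*}$ tends to Lebesgue measure. As $\mes(\overline U)<dw$, there is $0<\alpha<1$ such that
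\begin{equation}\label{5.1}
\#(\Gamma^*\cap U)+4d\alpha p\le D:=d(p-1)-\lceil\alpha p\rceil
\end{equation}
for all large $p$.

A $\Gamma$-periodic $u:L\to\R^d$ is a function on the cyclic group $L/\Gamma$. We normalize its norm and its Fourier coefficients $\hat u(j)\in\C^d$ so that
\[
\|u\|^2=\frac1p\sum_{n\in L/\Gamma}|u(n)|^2=\sum_{j=0}^{p-1}|\hat u(j)|^2 .
\]

\begin{lemma}\label{lem51}
For every $E\subset\{1,\dots,p-1\}$ with $\#E\le\alpha p$, there is a $\Gamma$-periodic $u\in Z$ such that $\hat u$ vanishes on $E$ and
\begin{equation}\label{5.2}
\|u\|^2\ge\alpha\eps^2,\qquad \max_j|\hat u(j)|^2\le\tau^2:=\frac{d\eps^2}{\alpha p}.
\end{equation}
\end{lemma}

\begin{proof}
The functions $L/\Gamma\to[-\eps,\eps]^d$ of mean zero form a convex polytope of dimension $d(p-1)$. Let $\Pi$ be the union of its faces of dimension at most $D$. It is shift-invariant, and is $(D-1)$-connected, being the $D$-skeleton of a contractible complex. Each $u\in\Pi$ has at least $\alpha p$ coordinates equal to $\pm\eps$, and hence $\|u\|^2\ge\alpha\eps^2$.

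Associate to $u\in\Pi$ the complex vector $\Xi(u)$ which consists of the following entries:
\begin{enumerate}
\item the sums $\sum_{n\in L/\Gamma}e(-\langle t,n+u(n)\rangle)$, for one $t$ from each pair $\pm t$ of nonzero points of $\Gamma^*\cap U$;
\item the vectors $\hat u(j)$, for $j\in E$;
\item the vectors $\hat u(j)\max(|\hat u(j)|-\tau,0)$, for $1\le j\le p-1$.
\end{enumerate}
By Poisson's formula, the entries (i) vanish exactly when $u\in Z$. So it suffices to find a zero of $\Xi$.

A shift of $u$ multiplies each entry by a nontrivial character of $L/\Gamma$. For (i) this uses $U\cap L^*=\{0\}$. Since $p$ is prime, the resulting action on the target space is free away from the origin. Further, $\|u\|^2\le d\eps^2$, so at most $\alpha p$ of the vectors (iii) are nonzero. By \eqref{5.1}, the values of $\Xi$ lie in a finite union of complex coordinate subspaces of real dimension at most $D$. The unit vectors in this union form a free complex of dimension at most $D-1$ (a subcomplex of a join of $p$-gons). If $\Xi$ had no zero, the map $\Xi/|\Xi|$ would contradict \thmref{dold}.
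\end{proof}

\begin{lemma}\label{lem52}
Suppose that $Z$ has entropy zero, and let $\rho>0$. Then the $\Gamma$-periodic elements of $Z$ can be divided into $e^{o(p)}$ classes of $\|\cdot\|$-diameter at most $\rho$.
\end{lemma}

\begin{proof}
For a large cube $Q$ in $L$, the restrictions $u|_Q$, $u\in Z$, fall into $e^{o(\#Q)}$ classes of uniform diameter at most $\rho/2$. Fix $N$ with $4d\eps^2e^{-N}\le\rho^2/2$. For large $p$ the cube $Q$ injects into $L/\Gamma$, and a random choice gives $\lceil Np/\#Q\rceil$ translates of $Q$ which cover all but a fraction $e^{-N}$ of $L/\Gamma$. Two periodic elements that are in the same class on each of these translates are at distance at most $\rho$. Now let $p$, and then $Q$, tend to infinity.
\end{proof}

\begin{proof}[Proof of \thmref{thmC}]
Let $Z_p$ be the set of $\Gamma$-periodic elements of $Z$ that satisfy \eqref{5.2}. For $v\in Z_p$ let $S(v)$ be the set of indices $j$ with $|\hat v(j)|^2\ge\alpha\eps^2/(2p)$. These coefficients contribute at least $\alpha\eps^2/2$ to $\|v\|^2$, and each contributes at most $\tau^2$. Hence $\#S(v)\ge cp$, where $c=\alpha^2/(2d)$.

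Assume that the entropy is zero, and fix $\rho>0$ with $\rho^2<c\alpha^2\eps^2/8$. By \lemref{lem52} there is a $\rho$-dense subset $\mathcal N\subset Z_p$ with $e^{o(p)}$ elements. Form $E$ by including each of $1,\dots,p-1$ independently with probability $\alpha/2$. By Chernoff's bound, each of the inequalities
\[
\#E\le\alpha p,\qquad \#(E\cap S(v))\ge c\alpha p/4\quad(v\in\mathcal N)
\]
fails with probability at most $e^{-c'p}$, where $c'>0$ is independent of $p$ and $v$. So for large $p$ some $E$ satisfies all of them. \lemref{lem51} gives $u\in Z_p$ with $\hat u=0$ on $E$. Then for every $v\in\mathcal N$,
\[
\|u-v\|^2\ge\sum_{j\in E\cap S(v)}|\hat v(j)|^2\ge c\alpha^2\eps^2/8>\rho^2,
\]
a contradiction.
\end{proof}

\section{A function with no periodic tiling at level one}\label{sec:line}

\subsection{}
The translation set in \thmref{thmD} will be a Fourier quasicrystal of the kind found by Kurasov and Sarnak \cite{KS20}, tuned so that certain frequencies are absent. Fix an irrational $0<\theta<1/3$. For a positive integer $K$ let
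\[
S_+=\{j\theta:j\ge1,\ j\ne2,3\}\cup\big(\{k+j\theta:k\ge1,\ j\ge-3k\}\setminus\{K\}\big),
\]
where $j,k$ are integers, and let $S=S_+\cup\{0\}\cup(-S_+)$. Since $k+j\theta=k(1-3\theta)+(j+3k)\theta$, the elements of $S_+$ are positive and $\#(S_+\cap[0,R])=O(R^2)$.

\begin{lemma}\label{lem61}
If $K$ is large enough, there is a Delone set $\Lam\subset\R$ such that $\hat\delta_\Lam$ is a measure supported by $S$, with unit mass at the origin.
\end{lemma}

\begin{proof}
For a small $b\ge0$ let
\[
P(z)=1+bz+\frac{(bz)^2}2+\frac{(bz)^3}6 .
\]
The function $\ell=\log P$ is analytic near the closed unit disk and has real Taylor coefficients. Those of $z^2$ and $z^3$ vanish, since $P(z)=e^{bz}+O(z^4)$. Writing $z=e(\theta x)$, put
\[
\Psi(x)=x-\frac1\pi\Im\ell(z),\qquad\text{so that}\quad \Psi'(x)=1-2\theta\Re\big(z\ell'(z)\big).
\]
For small $b$ we have $1/2\le\Psi'\le2$. Thus $\Lam=\Psi^{-1}(\Z)$ is a Delone set, and Poisson's formula gives
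\[
\delta_\Lam=\Psi'\sum_{k\in\Z}e(k\Psi)=\Psi'+\sum_{k\ne0}\frac{(e(k\Psi))'}{2\pi ik}.
\]
The function $\Psi'$ has mean $1$ and frequencies $j\theta$ with $|j|\ne2,3$. For $k\ge1$ the function
\[
e(k\Psi(x))=e(kx)\,\big(P(1/z)/P(z)\big)^k
\]
has frequencies $k+j\theta$ with $j\ge-3k$. The terms with $k\le-1$ are the complex conjugates of these.

It remains to eliminate the frequencies $\pm K$. The frequency $K$ occurs only in $e(K\Psi)$. Since $\Im\ell(e(t))$ is odd, its coefficient there is
\[
c(b)=\int_0^1\cos\big(2K\Im\ell(e(t))\big)\,dt .
\]
We have $c(0)=1$. As $K\to\infty$, the value $c(3/(2K))$ tends to the Bessel integral $\int_0^1\cos(3\sin2\pi t)\,dt=J_0(3)<0$. So for large $K$ there is $0<b<3/(2K)$ with $c(b)=0$.
\end{proof}

\begin{lemma}\label{lem62}
There is a positive, exponentially decaying Schwartz function $f$ with $\int f=1$, such that the real zeros of $\hat f$ are exactly the points of $S\setminus\{0\}$.
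\end{lemma}

\begin{proof}
Define $f_0$ by $\hat f_0(t)=e^{-t^4}\prod_{s\in S_+}(1-t^4/s^4)$. The product is an entire function bounded by $\exp(C|t|^2)$. Hence $f_0$ is a real Schwartz function which decays faster than any exponential, and $\int f_0=1$. Let $k$ be the multiple of $1/\cosh(\eps x)$ with integral $1$. Then $\hat k>0$, and $|k(x-y)-k(x)|\le(e^{\eps|y|}-1)k(x)$. For small $\eps$ the function $f=f_0*k$ therefore lies between $k/2$ and $3k/2$.
\end{proof}

\subsection{}
\begin{proof}[Proof of \thmref{thmD}]
With $\Lam$ and $f$ as in the two lemmas, $\hat f\cdot\hat\delta_\Lam=\delta_0$. So $f+\Lam$ is a tiling at level $1$.

Suppose that $f$ also tiles at level $1$ with a finite union of nonempty periodic sets $\Lam_i$. We may assume that their periods are pairwise incommensurable. Then any two of them have a finite intersection, and this affects only the absolutely continuous part of the Fourier transform of the union. Comparing atoms, we get $\hat f\cdot\sum\hat\delta_{\Lam_i}=\delta_0$. The supports of the measures $\hat\delta_{\Lam_i}$ meet only at the origin. Hence each support is contained in $S$, and the densities of the $\Lam_i$ add up to $1$.

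The support of $\hat\delta_{\Lam_i}$ generates a nonzero cyclic subgroup of $\Z+\Z\theta$. So it lies in $\Z s_i$, where $s_i=k_i+j_i\theta>0$ and the integers $k_i,j_i$ are coprime. Then $\Lam_i$ has period $1/s_i$, and its density is $n_is_i$, where $n_i$ is the number of its points in a period. Some positive multiple of $s_i$ belongs to $S_+$. Therefore either $s_i=\theta$, or $k_i\ge1$ and $j_i\ge-3k_i$.

As $\theta$ is irrational, the relation $\sum n_is_i=1$ gives $\sum n_ik_i=1$ and $\sum n_ij_i=0$. So exactly one of the sets has $k_i\ne0$, and it is an arithmetic progression of density $1-n\theta$ with $n\in\{0,1,2,3\}$. If $n=0$ it is a translate of $\Z$, which is impossible because $K\notin S$. Otherwise there is one more set, with $n$ points in a period of length $1/\theta$. Since $2\theta,3\theta\notin S$, we obtain $n$ unimodular numbers with
\[
z_1^2+\dots+z_n^2=z_1^3+\dots+z_n^3=0 .
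\]
Clearly $n\ne1$. Let $q=z_2/z_1$. If $n=2$ then $q^2=q^3=-1$, which is impossible. If $n=3$ then $q^2$ and $q^3$ are both primitive cube roots of unity. But then their ratio $q$ satisfies $q^3=1$, again a contradiction.
\end{proof}

\section{Lattice tilings at another level}\label{sec:latt}

\subsection{}
The following lemma is essentially due to Olevskii and Ulanovskii \cite{OU20}. We include a proof, since we assume no growth condition on the spectrum.

\begin{lemma}\label{lem7}
Let $\Lam\subset\R$ be a nonempty set of bounded density such that $S=\supp\hat\delta_\Lam$ has no finite accumulation point. Then $\hat\delta_\Lam=\sum_{s\in S}a(s)\delta_s$, and there is a nonconstant exponential polynomial $E(z)=1+\sum_{\tau>0}c_\tau e(\tau z)$ such that, for large $\Im z$,
\begin{equation}\label{7.1}
\log E(z)=-\sum_{s>0}\frac{a(s)}s\,e(sz).
\end{equation}
\end{lemma}

\begin{proof}
The convolution of $\delta_\Lam$ with any Schwartz function is bounded, so no derivatives of point masses occur in $\hat\delta_\Lam$. For a compact interval $I$ disjoint from $S$, choose a smooth function $h_I$ supported by $I$ with integral $1$, and put
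\[
F_I(z)=\sum_{\lambda\in\Lam}\frac1{z-\lambda}\int h_I(t)\,e\big(t(z-\lambda)\big)\,dt,\qquad z=x+iy .
\]
This function is meromorphic, with simple poles of residue $1$ on $\Lam$. Integration by parts shows that $F_I(z)=O(\max_{t\in I}e^{-2\pi ty})$ for $|y|\ge1$. It also shows that if $I$ lies to the left of $I'$, then
\[
F_I(z)-F_{I'}(z)=-2\pi i\sum_{s\text{ between $I$ and $I'$}}a(s)\,e(sz).
\]
Let $F=F_I$, with $I$ immediately to the right of the origin. There is an entire function $E$ with zero set $\Lam$ such that $E'/E=F$ and $E\to1$ as $y\to+\infty$. Moving $I$ to the right, we obtain \eqref{7.1} as an asymptotic expansion for $y\to+\infty$, uniformly in $x$. Moving $I$ just to the left of the origin, we obtain $F=2\pi i\,a(0)+O(e^{-c|y|})$ for $y\le-1$.

The function $F$ is bounded on the lines $y=\pm1$, and on vertical segments joining them which keep a fixed distance from $\Lam$. Such segments can be found above every unit interval. Hence $E$ is bounded on these lines and segments, and by the maximum principle in the whole strip $|y|\le1$. So $E$ is bounded for $y\ge0$ and is $O(e^{2\pi a(0)|y|})$ for $y\le0$. By the Paley--Wiener theorem, $\hat E$ is supported in $[0,a(0)]$.

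Take $T>a(0)$. Exponentiating the expansion gives an exponential polynomial $Q$ with non-negative frequencies such that $E-Q=O(e^{-2\pi Ty})$ for $y\ge0$. Then $\hat E=\hat Q$ on $(-\infty,T)$, so $E$ is itself an exponential polynomial. It is nonconstant because it has zeros. The series for $\log E$ now converges for large $y$, and must agree with the asymptotic expansion.
\end{proof}

\begin{remark*}
The function $E$ can be formed in the same way for any $\Lam\in\TT_w$ on the line. For each $T<1$ it satisfies $E=1+O(e^{-2\pi Ty})$ for $y\ge0$, and $E=c\,e(wz)(1+O(e^{-2\pi T|y|}))$ for $y\le0$. If $w<2$, take $T>w/2$ and apply Liouville's theorem to $e(-wz/2)(E-1-c\,e(wz))$. This gives $E=1+c\,e(wz)$, so $\Lam$ is an arithmetic progression. Thus for $d=1$ the constants in Theorems \ref{thmB} and \ref{thmC} cannot be improved.
\end{remark*}

\subsection{}
\begin{proof}[Proof of \thmref{thmE}]
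Let $f+\Lam$ be the given tiling. By \cite[Theorem 4.1]{KL16}, the symmetric set $S=\supp\hat\delta_\Lam$ is contained in $\{\hat f=0\}\cup\{0\}$. So \lemref{lem7} applies, and it is enough to show that $S$ contains a lattice. Indeed, the periodization of $f$ over the dual lattice is then constant.

Identify the group generated by the frequencies of $E$ with $\Z^n$. The nonzero frequencies are positive numbers, so they span a pointed convex cone in $\R^n$. Choose an extreme ray of this cone, and let $s_0>0$ be its primitive element. The terms of $E$ on this ray, including the constant term, can be written as $\prod_{j=1}^m(1-\beta_je(s_0z))$ with $m\ge1$ and $\beta_j\ne0$. A sum of frequencies lies on the ray only if every summand does. Hence \eqref{7.1} gives
\[
a(ks_0)=s_0\,(\beta_1^k+\dots+\beta_m^k),\qquad k\ge1 .
\]
By the Skolem--Mahler--Lech theorem \cite{Lec53}, the integers $k$ for which $\sum\beta_j^k=0$ form the union of a finite set and finitely many full residue classes. This union does not contain $0$, so it is disjoint from $N\Z$ for some $N\ge1$. Therefore $Ns_0\Z\subset S$.
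\end{proof}

\section{Open problems}\label{sec:open}

\subsection{}
The tilings in \thmref{thmC} are small perturbations of a lattice, and so have Bragg peaks. For $d\ge2$, does $\TT_w$ carry a mixing process, or even an isotropic mixing one, for every $\chi<1/2$? In the plane, must every stationary process in $\TT_w$ have entropy zero when $\chi>1/2$?

\subsection{}
For a general $f\in L^1(\R)$, the question from \cite{KL16} remains open when the level is allowed to change. By the argument above, a positive answer would follow from the following statement: if $\Lam\subset\R$ is a nonempty set of bounded density and $\delta_\Lam$ has a gap, then $\supp\hat\delta_\Lam$ contains a lattice.

\end{document}
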